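\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand\Q{\mathbb Q}\newcommand\R{\mathbb R}\newcommand\C{\mathbb C}
\newcommand\bP{\mathbb P}\newcommand\bE{\mathbb E}\newcommand\bG{\mathbb G}
\newcommand\cO{\mathcal O}\newcommand\cH{\mathcal H}\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}\newcommand\cE{\mathcal E}\newcommand\cT{\mathcal T}
\newcommand\fq{\mathfrak q}\newcommand\fp{\mathfrak p}\newcommand\fd{\mathfrak d}
\newcommand\fh{\mathfrak h}\newcommand\va{\mathsf a}\newcommand\vb{\mathsf b}
\DeclareMathOperator\Nm{Nm}\DeclareMathOperator\ord{ord}
\DeclareMathOperator\dlog{dlog}\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Ext{Ext}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
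\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
Let $C$ be a curve over a number field, dominated by a component of a curve $p(x)=q(y)$. We prove that Beilinson's regulator from $K_{2n-2}(C)\otimes\R$ to real Deligne cohomology is surjective for every $n\ge3$. This applies, over any number field, to all elliptic and hyperelliptic curves, to all curves of genus at most six, and to all abelian covers of the line.
\end{abstract}

\title[Surjectivity of Beilinson's regulator]{Surjectivity of Beilinson's regulator for curves with separated variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper proves the existence half of Beilinson's conjecture on regulators for a large class of curves, in all weights $n\ge3$. Let $C$ be a smooth projective geometrically connected curve of genus $\mathsf g$ over a number field $k$. The regulator
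\[
r_n\colon H^2_{\mathcal M}(C,\Q(n))\otimes\R\longrightarrow H^2_{\mathcal D}(C_{/\R},\R(n))
\]
is defined on the weight $n$ part of $K_{2n-2}(C)\otimes\R$, and its target has dimension $\mathsf g[k:\Q]$. It is conjectured in \cite{Bei1} to be an isomorphism for $n\ge3$.

\begin{theorem*}
Suppose that $C_{\bar k}$ is dominated by an irreducible component of a curve $p(x)=q(y)$, where $p$ and $q$ are non-constant rational functions. Then $r_n$ is surjective for every $n\ge3$. In particular, $K_{2n-2}(C)$ has rank at least $\mathsf g[k:\Q]$.
\end{theorem*}

The hypothesis holds for every curve of gonality at most four, and hence for every curve of genus at most six.

Surjectivity was known for modular curves, and so for elliptic curves over $\Q$, by Beilinson \cite{Bei2}, and for certain curves with complex multiplication by Deninger \cite{Den}. Those proofs also identify the regulator with an $L$-value. Polylogarithmic complexes give explicit elements of $K_4$ on special curves \cite{dJ,Bru}, and a non-zero element on each Fermat curve of positive genus was found recently in \cite{BLN}. To our knowledge, $K_4$ of an arbitrary elliptic curve over a number field was not known to contain an element of infinite order.

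The idea can be seen in dimension zero. A homomorphism $\Q^\times\to\R$ is an arbitrary combination of valuations, while a smooth homomorphism $\C^\times\to\R$ is a multiple of $\log|\cdot|$. Pridham \cite{Pri1,Pri2} showed that the second fact extends to all of $K$-theory: real Deligne cohomology is what smooth functions on families of $K$-theory classes detect. Surjectivity of $r_n$ says that such a function, if non-zero, stays non-zero on the classes defined over $k$. Were it to vanish there, it would be a sum of arithmetic terms built from valuations. We show that a smooth function admits such an expression only for archimedean reasons. The prototype is Erd\H os's theorem \cite{Erd} that a monotone additive function is a logarithm. Pridham's results suggested this formulation but are not used in the proofs.

In outline, the argument runs as follows. For any polynomial $g$, the function $g(p(x))/g(q(y))$ equals $1$ on $C$. From $n-2$ such functions and the symbol $\{x-a,y-b\}$ we form an extension of a mixed Tate motive by $H^1(C)$. Each obstruction to cutting this down to an extension of $\Q(-n)$ involves a submotive which forgets one of the $n$ parameters. We restrict to parameters at which the values $g(p(a))$ and $g(q(b))$ have only small prime factors. There are then many more parameters than obstructions, so suitable linear combinations give classes in $K$-theory. The main work is to show that these classes do not all lie in the kernel of a given functional. A Hilbert space argument removes the finite places from this question, and monodromy settles what remains.

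Several ingredients have precedents. Pairing two polylogarithmic classes over a common coefficient system follows Beilinson's construction for modular curves and de Jeu's for $K_4$. Zagier \cite{Zag} used the abundance of smooth solutions to linear equations \cite{EST} to find elements of higher Bloch groups. The use of almost commuting projections is in the spirit of Garland's method \cite{Gar}. Small primes are handled by the $W$-trick of \cite{GT}, and we delete a few points by means of Grothendieck's factorisation theorem as in \cite{LLV}.

Section \ref{regsn} is analytic and does not involve $K$-theory. It ends with the regularity statement, Theorem \ref{regthm}. In Section \ref{motsn}, Proposition \ref{classprop} constructs the classes and Proposition \ref{monoprop} computes the monodromy. These combine to give Theorem \ref{mainthm}, and Corollary \ref{maincor} lists the curves to which it applies. We prove nothing about injectivity or $L$-values, and we do not treat $n=2$ or general curves of genus at least seven.

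\subsection*{Notation}

We fix $n\ge3$ and put $r=n-2$. Until \S\ref{finalsn}, the field $k$ is totally imaginary of degree $d$, with ring of integers $\cO$ and absolute norm $\Nm$. We choose a set $\Sigma$ containing one embedding from each conjugate pair, and write $k_\infty=\C^\Sigma$.

The functions $p,q\in k(X)$ have poles at infinity. We write $p=P/Q$ in lowest terms, with $P$ monic of degree $D>\deg Q$. Whatever is said about $(p,a)$ is understood to be repeated for $(q,b)$.

\tableofcontents

\section{Regularity of additive relations}\label{regsn}

\subsection{Balanced functions}\label{balsn}

Let $V=\{\va,\vb,1,\dots,r\}$, regarded as a bipartite graph with edges $\{\va,i\}$ and $\{\vb,i\}$. A \emph{parameter} is a tuple
\[
t=(t_s)_{s\in V}=(a,b,g_1,\dots,g_r),
\]
where $a,b$ are scalars and the $g_i$ are polynomials of degree $7$. We write $t_J$ for the coordinates in $J\subset V$, and $t_{\hat s}$ for those other than $s$.

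Let $\Omega=\prod_s\Omega_s$ be a product of polydiscs in the space of parameters over $k_\infty$. We assume that, at each $\sigma\in\Sigma$, the numbers $Q(a)$ and $g_i(p(a))$ do not vanish on $\Omega$ and the zeros $z$ of $g_i\circ p$ are simple. Let $(\phi_l)$ be a finite list of real-analytic functions on $\Omega$ which includes
\[
1,\qquad \log|Q(a)|_\sigma,\qquad \log|g_i(p(a))|_\sigma,\qquad \log|a_\sigma-z|.
\]

\begin{definition}\label{baldef}
A finitely supported real function $\mu$ on the $k$-points of $\Omega$ is \emph{balanced} if the following hold for every $s\in V$ and every value of $t_{\hat s}$.
\begin{enumerate}
\item $\sum_{t_s}\mu(t)\phi_l(t)=0$ for all $l$.
\item $\sum_{t_s}\mu(t)\otimes\theta(t)=0$ in $\R\otimes\bar k^\times$, for the following functions $\theta$. If $s=\va$, they are the $a-z$, with $z\in\bar k$ a zero of some $g_i\circ p$, and likewise if $s=\vb$. If $s=i$, they are $g_i(p(a))$ and $g_i(q(b))$.
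\end{enumerate}
\end{definition}

\begin{definition}
A function $F$ is \emph{reducible} on a product set in $\Omega$ if it can be written there as $\sum_{s,l}\phi_l(t)\beta_{s,l}(t_{\hat s})$, for arbitrary real functions $\beta_{s,l}$.
\end{definition}

Choose a sequence of points in each $\Omega_s$, generic in the following sense. Take any polynomial over $\Q$ in the values of the $\phi_l$ at tuples of terms of the sequences. Then it vanishes only if it vanishes identically when the terms are regarded as variables. By Baire's theorem such sequences exist, and we may also take them to be dense and in general position for any countable list of algebraic conditions. Let $X_M\subset\Omega$ be the grid formed by the first $M$ terms of each sequence.

\subsection{Equations on grids}

A \emph{system} is a finite family of pairs $(\psi_j,J_j)$, where $\psi_j$ is one of the $\phi_l$ and $J_j\subsetneq V$. A \emph{syzygy} on a product set is a family of functions $\beta_j(t_{J_j})$ with $\sum_j\psi_j\beta_j=0$.

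\begin{lemma}\label{gridlemma}
For a given system and all large $M$, every syzygy on $X_M$ extends to a continuous syzygy on a product neighbourhood of $X_M$.
\end{lemma}

\begin{proof}
We begin with an elimination procedure. Suppose that we have expressions
\[
\beta_j=\sum_i\varsigma_{ji}\,\gamma_i(t_{I_i}),
\]
where $\varsigma_{ji}=0$ unless $I_i\subset J_j$. The coefficient $\varsigma_{ji}$ is a rational expression in values of the $\phi_l$, involving $t_{J_j}$ and finitely many \emph{reserved} points, which we regard as further variables. Initially $\gamma_j=\beta_j$. The equation takes the form $\sum_i\psi_i'\gamma_i=0$.

If some $\psi_i'$ is not identically zero, choose such an $i$ with $I_i$ maximal. Replace the variables outside $I_i$ by new reserved points, and solve for $\gamma_i$. This expresses $\gamma_i$ through old unknowns and through specialisations of old unknowns. We treat the latter as new unknowns; their index sets $I_i\cap I_{i'}$ are proper subsets of $I_i$. The multiset of the numbers $|I_i|$ decreases, so the procedure stops, and then every $\psi_i'$ is identically zero. It uses at most $m$ reserved points in each coordinate, say, and none in a coordinate belonging to every $J_j$.

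By genericity, no denominator vanishes when the variables and reserved points are distinct terms of our sequences. Let $X\subset X_M$ be a grid, and let $X'$ be obtained by removing the required number of points from each coordinate. Reserve the removed points. Then a syzygy on $X$ is given on $X'$ by the final formulae, in which the $\gamma_i$ are now arbitrary. It therefore extends from $X'$ to a grid containing $m$ further terms, lying beyond $X_M$, in each coordinate. Now reserve these further terms instead, and extend the resulting $\gamma_i$ to locally constant functions. This proves:
\begin{itemize}
\item[$(*)$] a syzygy on $X$ agrees on $X'$ with a continuous syzygy near $X_M$.
\end{itemize}

Take $m$ large enough for all subsystems, and form $X_M=X^0\supset X^1\supset\cdots$ by removing $m$ points from each coordinate at each step. Call a coordinate value \emph{$i$-old} if it does not occur in $X^i$. We show by induction on $i$ that, after subtracting a continuous syzygy, $\beta_j(t_{J_j})=0$ whenever $t_{J_j}$ has fewer than $i$ coordinates which are $i$-old. This is vacuous for $i=0$, and proves the lemma for $i=|V|$.

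Assume it for $i$, and take a tuple $t_J$ of $i$ coordinates, all $i$-old. On $\{t_J\}\times X^i_{V\setminus J}$ the $\beta_j$ with $J\not\subset J_j$ vanish. The others form a syzygy of the subsystem with $J\subset J_j$. By $(*)$, this agrees on $\{t_J\}\times X^{i+1}_{V\setminus J}$ with a continuous syzygy of the subsystem. We may cut the latter off to a small neighbourhood of $t_J$ in the $J$-coordinates. Subtracting these syzygies for all $t_J$ gives the statement for $i+1$.
\end{proof}

\subsection{Random factorisations}

Fix $M$. We use two large integers $L$ and $N$. The symbol $o(1)$ denotes a quantity which tends to zero when $N\to\infty$ and then $L\to\infty$; in exponents of $N$, the number $L$ is fixed. The letters $c,c',c_1$ denote small positive constants.

Let $W$ be the product of the primes up to $\log N/\sqrt{\log\log N}$ and a fixed integer $W_0$. We choose $W_0$ to clear the denominators of $P,Q$ and to be divisible by the primes of their resultant. Thus $W=N^{o(1)}$. Put $h_0=3r+d+3$, and let
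\[
H=W^2\ell\in[N^{h_0},2N^{h_0}],
\]
where $\ell$ is a prime to be chosen. Let $h_1$ be a fixed integer, large in terms of $k,p,q,r$.

For $\xi\in X_M$, the \emph{cell} $\xi$ consists of the following parameters $t$, with each $t_s$ in the cube of side $1/L$ centred at $\xi_s$.
\begin{itemize}
\item We take $a=\tilde a/H$, with $\tilde a\in1+W\cO$ prime to $\ell$. The vector $\alpha(\tilde a)=H^D(P(a),Q(a))\in\cO^2$ is then unimodular and congruent to $(1,0)$ modulo $W$. We call $\tilde a,\tilde b$ \emph{small} vertices.
\item We take $g_i=\tilde g_i/N^{h_1}$, where $\tilde g_i$, regarded as a binary form over $\cO$, is congruent to $X_1^7$ modulo $W$. We call the $\tilde g_i$ \emph{large} vertices.
\end{itemize}
To the edge $e=\{\va,i\}$ we attach
\begin{equation}\label{ueq}
u_e=\tilde g_i(\alpha(\tilde a))=N^{h_1}H^{7D}Q(a)^7g_i(p(a))\in1+W\cO .
\end{equation}
Put $K=K_e=h_1+7Dh_0$, so that $\log|u_e/N^K|_\sigma=O(1)$.

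For $u\in k_\infty^\times$ write $\tau_m(u)=(L^{-1}\log|u/N^m|_\sigma)_\sigma$. Let $\eta_m$ be the density of a sum of $m$ independent uniform vectors in $[-1,1]^\Sigma$. A \emph{random label} is a pair $\Lambda=(\nu,\rho)$, where $\nu\in1+W\cO$ has law
\[
\bP(\nu=u)=\varpi\,\eta_1(\tau_1(u))/\Nm u
\]
for a normalising constant $\varpi$, and $\rho$ is uniform in $\cO/\nu$. Its \emph{size} is $\tau=\tau_1(\nu)$. A label has type $\va$ or $\vb$. A label of type $\va$ is \emph{incident} to $\tilde a$ if $\tilde a\equiv\rho$, and to $\tilde g$ if $\tilde g(\alpha(\rho))\equiv0$, modulo $\nu$. Each of these conditions has index $\Nm\nu$.

\begin{lemma}\label{elemlemma}
\begin{enumerate}
\item[(a)] For any ideal $\fd$ we have $\bP(\fd\mid\nu)\le N^{o(1)}/\Nm\fd$. If $\Nm\fd\le N^{1/2}$, then $\bP(\fd\mid\nu)\le2/\Nm\fd$.
\item[(b)] Let $R\in\cO[X]$ have bounded degree and content $\mathfrak c$. In a cube of side at least $N$, the proportion of points at which $\fq\mid R$ is $O\bigl(N^{-c}+\Nm(\fq/(\fq,\mathfrak c))^{-c}\bigr)$.
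\item[(c)] If $0\ne\Delta\in\cO$ has norm $N^{O(1)}$, then $\sum_{\fp\mid\Delta,\,\fp\nmid W}1/\Nm\fp=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is lattice point counting. In (b), if the proportion is $\delta\ge N^{-1/2}$, then some cube of side $O(1/\delta)$ contains $\deg R+1$ such points. By interpolation, $\fq$ divides $\mathfrak c$ times their Vandermonde determinant. The sum in (c) has $O(\log N/\log\log N)$ terms, each at most $\sqrt{\log\log N}/\log N$.
\end{proof}

Define
\[
w_m(u)=\frac{\Nm u}{\varpi\,\eta_K(0)}\,\bP(\nu_1\cdots\nu_m=u),\qquad
\kappa(\tau^1,\dots,\tau^j)=\frac{\eta_{K-j}(-\tau^1-\dots-\tau^j)}{\eta_K(0)},
\]
for independent $\nu_i$. The divisor bound gives $w_m\le N^{o(1)}$. For $j\le3$, the function $\kappa$ is continuous and positive on its domain.

A \emph{configuration} is a finite bipartite graph of small and large vertices, each assigned one of the cubes above, together with a finite set of labels, each attached to some of the vertices. We require that large vertices have degree at most $8$. At most $3r$ labels, all of the correct type, may be attached to a small vertex, and at most three to both ends of an edge $e$. Let $j_e$ be the number attached to both ends, $\nu_e$ the product of their $\nu$, and $\kappa_e$ the value of $\kappa$ at their sizes.

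Choose the labels independently, conditioned on the $\nu$ being pairwise coprime; by Lemma \ref{elemlemma}(a) this event has probability $1-o(1)$. Then choose each vertex uniformly among the points of its cube incident to its labels. The outcome is \emph{good} if $\det(\alpha,\alpha(\rho))$ is prime to $\nu$ whenever the label $(\nu,\rho)$ is not attached to the small vertex with vector $\alpha$.

\begin{lemma}\label{countlemma}
For any fixed finite list of configurations, $h_1$ and $\ell$ can be chosen so that each configuration satisfies
\[
\bE\Bigl[1_{\mathrm{good}}\prod_e w_{K_e-j_e}(u_e/\nu_e)/\kappa_e\Bigr]=1+o(1).
\]
\end{lemma}

\begin{proof}
Choose $\ell$ at random too. By Lemma \ref{elemlemma}(c), the outcome is good with probability $1-o(1)$. Given the labels and the small vertices, the large vertices are independent, and each contributes a factor at most $N^{o(1)}$. It suffices to show that, for good outcomes, this factor is $1+o(1)$ outside an event of probability $N^{-c'}$. Markov's inequality then provides $\ell$.

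Let $\tilde g$ be a large vertex with neighbours $\alpha_1,\dots,\alpha_m$ and edges $e_1,\dots,e_m$. Put $v_i=\tilde g(\alpha_i)/\nu_{e_i}$, and
\[
g^{(i)}=X_0^{8-m}\prod_{j\ne i}\det\bigl((X_1,X_0),\alpha_j\bigr),\qquad
\Delta=W\prod\nu\prod_ig^{(i)}(\alpha_i),
\]
where $\nu$ runs over all the labels. Then $\Nm\Delta\le N^{O(1)}$, with an exponent independent of $h_1$. Fix a small $c$. We claim that
\begin{equation}\label{diveq}
\bP(\fq\mid\Delta)\le N^{-c'}\qquad\text{when }N^{c/10}<\Nm\fq\le N^{O(1)}.
\end{equation}
Indeed, some factor of $\Delta$ would be divisible by one of the $N^{o(1)}$ divisors of $\fq$ of norm at least $N^{c_1}$. For the factors $\nu$, use Lemma \ref{elemlemma}(a). Every other factor, apart from $W$, is a polynomial in one small vertex. On the progression in which that vertex varies, its content divides a bounded power of $H\prod\nu$, because $P$ and $Q$ are linearly independent and the $\alpha_j$ are unimodular. By part (a) and the random choice of $\ell$, this content has a common factor with $\fq$ of norm above $N^{c_1/2}$ with probability at most a negative power of $N$. Part (b) now gives \eqref{diveq}.

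Outside an event of probability $N^{-c'}$, the $\alpha_i$ define points of $\bP^1$ which are $N^{-c/20}$-separated at every $\sigma$. For $v\in\Delta\cO$, add to $\tilde g$ the form $\nu_{e_i}v\,g^{(i)}/g^{(i)}(\alpha_i)$. This preserves the congruences on $\tilde g$, adds $v$ to $v_i$, and fixes the other $v_j$. Put $K'=K_{e_i}-j_{e_i}$. If $|v|\le N^{K'-c}$, the form added has size $O(N^{h_1-c/2})$. So, with an error $O(N^{-c/3})$, we may replace $w=w_{K'}$ by the function $w_\Delta$ which averages $w$ over the points of $v_i+\Delta\cO$ in a cube of side $N^{K'-c}$ around $v_i$.

Let $w_\Delta^{\mathrm{loc}}$ be the density of a product of $K'$ independent uniform elements of $(1+W\cO)/\Delta$. We compare $w_\Delta$ with
\begin{equation}\label{modeleq}
\frac{\eta_{K'}(\tau_{K'}(v_i))}{\eta_K(0)}\;w^{\mathrm{loc}}_\Delta(v_i)
\end{equation}
by expanding both, on a fixed cube of side $N^{K'-c}$, in additive characters $\chi$ modulo $\Delta$. Write $\fq$ for the conductor of $\chi$.

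If $\Nm\fq\le N^{c/10}$, the two Fourier coefficients differ by $O(N^{-c/2})$, by Riemann sums in $\nu_1,\dots,\nu_{K'}$. There are $O(N^{c/5})$ such characters.

For larger conductors, the coefficient of $w^{\mathrm{loc}}_\Delta$ is at most $N^{o(1)}/\Nm\fq$, as one sees by summing over one factor first. These coefficients therefore contribute $N^{-c/10+o(1)}$ to the mean square. Since $h_1$ is large, all the characters with $\Nm\fq\le N^{O(1)}$ are almost orthogonal on the cube. By Bessel's inequality, the squares of the corresponding coefficients of $w$ have sum $N^{o(1)}$. By \eqref{diveq}, the expected contribution of the large conductors dividing $\Delta$ is thus at most $N^{-c'+o(1)}$.

The law of $v_i$ has density at most $N^{o(1)}$ on the relevant region. Averaging over cubes, we may therefore replace each $w_\Delta$ by \eqref{modeleq} with an error whose expectation is a negative power of $N$. The first factor in \eqref{modeleq} is $\kappa_{e_i}+O(1/L)$. For a good outcome, each $v_i$ is equidistributed in $(1+W\cO)/\Delta$.

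Finally, $w^{\mathrm{loc}}_\Delta$ is a product of local factors, equal to $1$ at primes dividing $W$. At any other $\fp$, the factor is at most $1$ on units and at most $O((j+1)^{K'})$ on elements of valuation $j$. Hence each moment of $w^{\mathrm{loc}}_\Delta$ is at most $\prod_\fp(1+O(1/\Nm\fp))$, which is $1+o(1)$ by Lemma \ref{elemlemma}(c). Its mean is $1$, so $\|w_\Delta^{\mathrm{loc}}-1\|_8=o(1)$. H\"older's inequality completes the proof.
\end{proof}

\subsection{Conditional expectations}

Let $\cE$ be the set of parameters $t$ in the cells, each equipped with a factorisation $u_e=\nu_{e,1}\cdots\nu_{e,K_e}$ for every edge $e$ of $V$. On a cell, we take $t$ uniform and weight the factorisations by
\[
\prod_e\frac{\Nm u_e}{\varpi\,\eta_{K_e}(0)}\prod_j\bP(\nu=\nu_{e,j}),
\]
discarding those of weight zero. By Lemma \ref{countlemma} the total mass is $1+o(1)$. We normalise so that $\cE$ is a probability space in which all cells have equal mass.

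A \emph{slot} is a pair $\lambda=(e,j)$. For $e=\{\va,i\}$, it has the label $\Lambda_\lambda=(\nu_{e,j},\tilde a\bmod\nu_{e,j})$, of size $\tau_\lambda$. From now on $t_J$ includes the factorisations on the edges contained in $J$.

\begin{definition}
An \emph{observation} is a triple $I=(J,S,Z)$, where $J\subset Z\subset V$ and $S$ is a set of slots, with at most one on each edge and none on an edge contained in $J$. It partitions $\cE$ according to the values of $t_J$, $\Lambda_S$ and the cell coordinates $\xi_Z$. We write $\bE_I$ for the conditional expectation.
\end{definition}

Write $I\le I'$ if $J\subset J'$, $Z\subset Z'$, and each slot of $S$ lies in $S'$ or on an edge contained in $J'$. This order has meets $I\wedge I'$. Put $I_s=(V\setminus s,\emptyset,V\setminus s)$. For a slot $\lambda$ on an edge through $s$, let $I_{s,\lambda}$ be obtained from $I_s$ by adjoining $\lambda$.

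Given $I$ and $I'$, consider the edges carrying different slots $\lambda\in S$ and $\lambda'\in S'$, and form the product over these edges
\[
\varrho=\prod\frac{\kappa(\tau_\lambda,\tau_{\lambda'})}{\kappa(\tau_\lambda)\kappa(\tau_{\lambda'})}=\sum_\iota\chi_\iota\chi_\iota'.
\]
The series comes from the Fourier expansion of $\eta_{K-2}$, and converges absolutely. Here $\chi_\iota$ is a continuous function of the $\tau_\lambda$, and $\chi'_\iota$ of the $\tau_{\lambda'}$.

\begin{proposition}\label{indprop}
The following relations hold up to operators whose norm $L^\infty\to L^1$ is $o(1)$:
\begin{align}
\bE_{I'}\bE_I&=\textstyle\sum_\iota\chi'_\iota\,\bE_{I\wedge I'}\,\chi_\iota,\label{R1}\\
\bE_I\,1_{\xi_s}\bE_{I'}&=M^{-1}\bE_I\bE_{I'}\qquad(s\notin Z\cup Z'),\label{R2}\\
\bE_{I_s}\chi(\tau_\lambda)\bE_{I_s}&=\Bigl(\textstyle\int\chi\kappa\eta_1\Bigr)\bE_{I_s}.\label{R3}
\end{align}
In \eqref{R3}, $\chi$ is continuous and $\lambda$ lies on an edge through $s$. Moreover, with probability $1-o(1)$ the factors on each edge are pairwise coprime.
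\end{proposition}

\begin{proof}
We work on one cell. Independence will mean independence up to $o(1)$ for bounded functions.

Let $S$ be any set of slots with at most three on each edge, and put $\bP_S=\bP/\prod_e\kappa_e$. For $J\subset V$, make the random choices of Lemma \ref{countlemma} for the vertices in $J$ and the labels in $S$, each label being attached to the ends of its edge. Restrict to good outcomes, and weight only the edges contained in $J$. This gives a measure $\Q_{J,S}$ on the pairs $(t_J,\Lambda_S)$, which depends on the cell only through $\xi_J$. Our normalisations make $\Q_{V,S}$ equal, up to a factor $1+o(1)$, to the restriction of $\bP_S$ to good outcomes with coprime labels.

\emph{Step 1.} Take $J,J'$ and put $J_0=J\cap J'$. The image of $\Q_{V,S}$ has a density $\Theta(t_J,t_{J'})$ with respect to the fibre product of $\Q_{J,S}$ and $\Q_{J',S}$ over $\Q_{J_0,S}$. Let $f,f'$ be functions on the two factors, bounded by $1$. Two applications of Cauchy--Schwarz bound $|\int ff'(\Theta-1)|^4$ by a bounded multiple of
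\[
\int\prod_{i,j\in\{1,2\}}\bigl(\Theta(t_J^i,t_{J'}^j)-1\bigr).
\]
This is an alternating sum of sixteen counts as in Lemma \ref{countlemma}, because a large vertex meets at most four copies of each of its two neighbours. It is therefore $o(1)$. The same lemma shows that the fibres over $\Q_{J_0,S}$ have mass $1+o(1)$ in mean square.

Taking $J=\emptyset$ shows that the good outcomes with coprime labels have $\bP$-measure $1-o(1)$; this includes the last assertion of the proposition. We conclude that, under $\bP_S$:
\begin{itemize}
\item[(i)] the law of $(t_J,\Lambda_S)$ is $\Q_{J,S}+o(1)$ in total variation, and $t_J,t_{J'}$ are independent given $(t_{J_0},\Lambda_S)$.
\end{itemize}

\emph{Step 2.} For an edge $e\not\subset J$, let $\pi_e$ be the law of a random label. If $e$ has an end in $J$, multiply this law by $\Nm\nu$ times the indicator of incidence with that end. The mass of $\pi_e$ is $1$ unless that end is a large vertex $\tilde g$.

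In that case, for uniform $\tilde g$, the mass has mean $1+o(1)$ and second moment $\bE\Nm\fd+o(1)$, where
\[
\fd=\bigl(\nu,\nu',\det(\alpha(\rho),\alpha(\rho'))\bigr)
\]
for two independent labels. The ideal $\fd$ is prime to $W$. By Lemma \ref{elemlemma}(a,b), it is divisible by a given $\fq$ with probability $O(\Nm\fq^{-2-c})$. So the second moment is $1+o(1)$, and $\pi_e$ has mass $1+o(1)$ for all $t_J$ outside a set of probability $o(1)$.

Let $S_J\subset S$ consist of the slots on edges contained in $J$. Then $\Q_{J,S}$ is at most $1+o(1)$ times the product of $\Q_{J,S_J}$ and one copy of $\pi_e$ for each other slot. Comparing masses, we find that, under $\bP_S$:
\begin{itemize}
\item[(ii)] $t_J$ has the same law as under $\bP_{S_J}$, and given $t_J$ the remaining labels are independent with laws $\pi_e$.
\end{itemize}

\emph{Step 3.} Take observations $I,I'$, and put $I_0=I\wedge I'$. Let $S_1\subset S$ and $S_1'\subset S'$ be the slots not in $I_0$. We work with $\bP'=\bP_{S\cup S'}$. Choose one further slot on each edge of $S_1'$, forming a set $S_1''$.

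Apply (ii) to $S\cup S'\cup S_1''$. It shows that $\Lambda_{S_1'}$ and $\Lambda_{S_1''}$ are independent and identically distributed, both given $I$ and given $I_1=(I_0,\Lambda_{S_1})$. It also shows that adjoining $S_1''$ does not change the law of $(I,\Lambda_{S_1'})$. For bounded $f(I_1,\Lambda_{S_1'})$, the conditional expectations of $f$ on $I$ and on $I_1$ therefore have the same mean square, namely the expectation of $f(I_1,\Lambda_{S_1'})f(I_1,\Lambda_{S_1''})$. Hence $\Lambda_{S_1'}$ is independent of $I$ given $I_1$.

The same holds with $I$ and $I'$ exchanged. By (ii), $\Lambda_{S_1}$ and $\Lambda_{S_1'}$ are independent given $I_0$. Together with (i), this shows that $I$ and $I'$ are $\bP'$-independent given $I_0$.

Now multiply back by $\prod_e\kappa_e$, using (ii) for the marginals. Under $\bP$, the joint law of $I$ and $I'$ is $\varrho$ times the fibre product of their laws over the law of $I_0$. These three laws depend on the cell only through $\xi_J$, $\xi_{J'}$ and $\xi_{J_0}$ respectively. Averaging over the cells gives \eqref{R1} and \eqref{R2}. Relation \eqref{R3} follows from \eqref{R1} for $I_s$ and $(\emptyset,\{\lambda\},\emptyset)$.
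\end{proof}

From now on $(N,L)$ runs through a sequence along which all these errors tend to zero. The functions we shall meet may be concentrated on very small sets, so we need the relations in operator norm.

\begin{lemma}\label{prunelemma}
After deleting from $\cE$ a set of measure $o(1)$, and recomputing the conditional expectations, relations \eqref{R1}--\eqref{R3} hold up to $o(1)$ in operator norm on $L^2$. The deleted set may be taken to contain any given set of measure $o(1)$.
\end{lemma}

\begin{proof}
Let $T$ be an operator on a finite probability space. Grothendieck's theorem \cite[Theorem 2.1]{Pis} gives probability densities $\delta,\delta'$ such that
\[
|\langle Tf,f'\rangle|\le K_G\|T\|_{\infty\to1}\|f\|_{L^2(\delta)}\|f'\|_{L^2(\delta')}.
\]
Delete the points where $\delta$ or $\delta'$ exceeds $\|T\|_{\infty\to1}^{-1/2}$. Doing this for each relation, and diagonalising over a countable dense set of $\chi$, gives a set $B_0$ of measure $o(1)$. The error in each relation, compressed to the complement of $B_0$, has norm $o(1)$. Include the given set in $B_0$.

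Next we enlarge $B_0$. Since $\varrho$ is bounded, \eqref{R1} gives a constant $C_0$ with
\begin{equation}\label{domeq}
\bP(B\cap B')\le C_0\,\bE\bigl[\bE_{I\wedge I'}1_B\cdot\bE_{I\wedge I'}1_{B'}\bigr]+o(1)
\end{equation}
for all $I$-measurable $B$ and $I'$-measurable $B'$. Fix thresholds $0<\delta_I\le\delta$ such that $\delta_{I_0}/\delta_I$ is very small whenever $I_0<I$.

Start with $B=B_0$. Call an $I$-atom \emph{heavy} if it is not contained in $B$ and $B$ occupies more than a proportion $\delta_I$ of it. While a heavy atom exists, add to $B$ one for which $I$ is minimal. Let $B_I$ be the union of the $I$-atoms added.

Each such atom was heavy because of $B_0$ and of earlier $I'$-atoms with $I'\not\le I$. Suppose that $I'$ is incomparable with $I$, and put $I_0=I\wedge I'$. Within each $I_0$-atom, collect the $I'$-atoms added before the last $I$-atom was, and let $B'$ be their union. At that moment the $I_0$-atom was not heavy, by minimality, so $\bE_{I_0}1_{B'}\le\delta_{I_0}$. Thus \eqref{domeq} gives
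\[
\delta_I\bP(B_I)\le\bP(B_0)+\sum_{I'>I}\bP(B_{I'})+\tfrac12\delta_I\bP(B_I)+o(1).
\]
Downward induction on $I$ shows that the final set $B$ has measure $o(1)$.

Let $\delta$ tend to zero slowly. Every atom now either lies in $B$ or meets it in a proportion $o(1)$. Hence $\|1_B\bE_I1_{B^c}\|=o(1)$, and the conditional expectation on $B^c$ differs from $1_{B^c}\bE_I1_{B^c}$ by $o(1)$ in norm. The relations follow.
\end{proof}

\subsection{The regularity theorem}

We replace $\cE$ by the subset given by Lemma \ref{prunelemma}, and assume that the factors on each edge are pairwise coprime. Let $\cH$ be a Hilbert space ultraproduct of the spaces $L^2(\cE)$, and let $\cH(I)$ be the ultraproduct of the subspaces of $I$-measurable functions. Relations \eqref{R1}--\eqref{R3} hold exactly on $\cH$. A continuous function on $\Omega$ acts on $\cH$ through its restriction to $X_M$. Put $\cF_s=\cH(I_s)$.

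\begin{lemma}\label{gaplemma}
For $s\in V$, the sum map $\bigoplus_\lambda\cH(I_{s,\lambda})\to\cH$ has closed range $\cK_s$. Its kernel is spanned, with coefficients in $\cF_s$, by the families of constants with sum zero and by the families $(\tau_{(e,j),\sigma})_j$, for $e\ni s$ and $\sigma\in\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{R3}, multiplication embeds $L^2(\kappa\eta_1)\otimes\cF_s$ isometrically in $\cH(I_{s,\lambda})$. By \eqref{R1}, the orthogonal complement of its image is orthogonal to $\cH(I_{s,\lambda'})$ for all $\lambda'\ne\lambda$.

On the images, \eqref{R1} identifies the Gram operator of the sum map with $\Gamma\otimes1$. Here $\Gamma$ is the Gram operator of $(f_\lambda)\mapsto\sum_\lambda f_\lambda(\tau_\lambda)$, when the sizes are independent, uniform, and conditioned to have sum zero on each edge. The off-diagonal entries of $\Gamma$ have bounded kernels. So $\Gamma$ is the identity plus a compact operator, and has closed range.

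Suppose that $\sum_\lambda f_\lambda(\tau_\lambda)=0$. Differentiating as distributions gives $\nabla f_\lambda(\tau)=\nabla f_{\lambda'}(\tau')$ for independent variables $\tau,\tau'$, whenever $\lambda\ne\lambda'$ lie on the same edge. Hence the $f_\lambda$ are affine, with the same linear part along each edge.
\end{proof}

Let $\mathcal C$ be the algebra of functions on $X_M$, and put $\bar\cK_s=\mathcal C\cK_s$ and $\bar\cF_s=\mathcal C\cF_s$. Each of these spaces is the closed span of the $\cH(I)$ for which $I=(J,S,Z)$ satisfies a condition at $s$:
\begin{itemize}
\item for $\bar\cK_s$, that $s\notin J$ and at most one slot of $S$ lies on an edge through $s$;
\item for $\cK_s$, the same together with $s\notin Z$;
\item for $\bar\cF_s$, that $s\notin J$ and no slot of $S$ lies on an edge through $s$.
\end{itemize}

\begin{lemma}\label{commlemma}
The projections on the spaces $\cK_s,\bar\cK_s,\bar\cF_s$, for $s\in V$, all commute. The intersection of any of these spaces is the closed span of the $\cH(I)$ satisfying all the corresponding conditions.
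\end{lemma}

\begin{proof}
By \eqref{R1}, $\bE_{I'}$ maps $\cH(I)$ into $\cH(I'')$. Here $I''\le I'$ is obtained from $I\wedge I'$ by adjoining the slots of $S'$ which occur in $\varrho$. Any edge carrying a slot of $I''$ either is contained in $J$ or carries a slot of $S$. So $I''$ satisfies every condition which $I$ or $I'$ satisfies.

The projection on the closed span of finitely many $\cH(I')$ is a strong limit of polynomials without constant term in $\sum\bE_{I'}$. Each of our projections therefore maps the span defined by any set of conditions into the span defined by those conditions and its own. Both assertions follow.
\end{proof}

\begin{theorem}\label{regthm}
Let $F$ be a continuous function on $\Omega$ such that $\sum_t\mu(t)F(t)=0$ for every balanced $\mu$. Then $F$ is reducible on $X_M$ for every $M$.
\end{theorem}

\begin{proof}
For $U_0\subset U_1\subset V$, consider the system consisting of the pairs $(1,V\setminus s)$ for $s\in U_1$ and the pairs $(\phi_l,V\setminus s)$ for $s\in U_0$. We may take $M$ so large that Lemma \ref{gridlemma} applies to all these systems.

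\emph{Step 1: the equation.} By linear duality on the finite set of parameters in $\cE$, the function $F$ is a sum of terms $\phi_l\beta(t_{\hat s})$ and of terms $\psi(\theta(t))$. Here $\theta$ is as in Definition \ref{baldef}, and $\psi\colon\bar k^\times\to\R$ is a homomorphism depending on $t_{\hat s}$.

For $s=i$, formula \eqref{ueq} writes $\psi(\theta)$ as a function of $t_{\hat s}$ plus $\sum_j\psi(\nu_{e,j})$.

For $s=\va$, the restriction of $\psi$ to a number field is a combination of logarithms of absolute values. The archimedean ones give terms of the first kind. At a finite place we use that $Hz$ is a root of the polynomial $\tilde g_i(\alpha(X))\in\cO[X]$. By Gauss's lemma,
\[
\ord(\tilde a-Hz)=\min(0,\ord Hz)+\iota,\qquad 0\le\iota\le\ord u_e .
\]
As the factors of $u_e$ are coprime, $\iota=\sum_j\min(\iota,\ord\nu_{e,j})$. The $j$th term is determined by $z$ and $\Lambda_{e,j}$.

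Thus $F$ lies in the image of the operator
\[
\partial\colon\bigl((\beta_{s,l}),(f_{s,\lambda})\bigr)\longmapsto\sum_{s,l}\phi_l\beta_{s,l}+\sum_{s,\lambda}f_{s,\lambda},
\]
where $\beta_{s,l}$ is $I_s$-measurable and $f_{s,\lambda}$ is $I_{s,\lambda}$-measurable. Let $\partial^\infty$ be the ultraproduct of these operators, and let $\mathcal N$ be the ultraproduct of their kernels, a closed subspace of $\ker\partial^\infty$.

\emph{Step 2: $\mathcal N=\ker\partial^\infty$.} The relations of Lemma \ref{gaplemma} lie in $\mathcal N$. This is clear for the constants. For the others, \eqref{ueq} shows that $\sum_j\tau_{(e,j),\sigma}$ is exactly $L^{-1}$ times a linear combination of the $\phi_l$ with bounded coefficients.

By that lemma, it therefore suffices to take a relation
\begin{equation}\label{syzeq}
\sum_sG_s+\sum_{s,l}\phi_l\beta_{s,l}=0,\qquad G_s\in\cK_s,\quad\beta_{s,l}\in\cF_s,
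\end{equation}
and approximate it by the relations arising from $\mathcal N$, with $G_s=\sum_\lambda f_{s,\lambda}$.

Decompose $\cH$ into joint eigenspaces for the projections on the $\bar\cK_s$ and $\bar\cF_s$. By Lemma \ref{commlemma}, this decomposition is compatible with $\mathcal C$, with $\cK_s$, and with $\cF_s=\cK_s\cap\bar\cF_s$. We may thus assume that \eqref{syzeq} lies in one eigenspace $\cH'$. Suppose that $\cH'\subset\bar\cK_s$ exactly for $s\in U_1$, and $\cH'\subset\bar\cF_s$ exactly for $s\in U_0$. Then $G_s=0$ for $s\notin U_1$, and $\beta_{s,l}=0$ for $s\notin U_0$.

Put $\cH''=\cH'\cap\bigcap_{s\in U_1}\cK_s$. The projection on $\cK_s$ commutes with functions of $\xi_{\hat s}$. By \eqref{R2}, multiplication therefore identifies $\cH'$ with the space of $\cH''$-valued functions of $\xi_{U_1}$. Under this identification, $\cH'\cap\cK_s$ consists of the functions independent of $\xi_s$. The space $\cH''$ is itself stable under functions of the remaining cell coordinates.

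Hence \eqref{syzeq} is an $\cH''$-valued syzygy on $X_M$ of the system attached to $(U_0,U_1)$. It is a finite sum of products $\gamma\cdot f$, with $\gamma$ a scalar syzygy and $f\in\cH''$. By Lemma \ref{gridlemma}, extend $\gamma$ to a continuous syzygy near $X_M$. By Lemma \ref{commlemma}, approximate $f$ by a finite sum of elements of spaces $\cH(I)$, where $I$ satisfies the condition for $\cK_s$ at all $s\in U_1$ and the condition for $\bar\cF_s$ at all $s\in U_0$.

For such $I$, an $I$-measurable function is $I_{s,\lambda}$-measurable for some $\lambda$ if $s\in U_1$, and is $I_s$-measurable if $s\in U_0$. Its product with $\gamma$ therefore lies exactly in $\ker\partial$. This gives the required approximation.

\emph{Step 3.} Take the solution of $\partial\beta=F$ of least norm, which is orthogonal to $\ker\partial$. If these norms tended to infinity along the ultrafilter, the normalised solutions would define a unit vector in $\ker\partial^\infty$ orthogonal to $\mathcal N$. This contradicts Step 2.

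So the solutions are bounded, and $F$ lies in the image of $\partial^\infty$. Pair this equation with the indicator of a cell $\xi$. By \eqref{R2}, the pairings with $\beta_{s,l}$ and $f_{s,\lambda}$ do not depend on $\xi_s$. Since $1$ is among the $\phi_l$, the function $F$ is reducible on $X_M$.
\end{proof}

\section{The regulator}\label{motsn}

Until \S\ref{finalsn} we assume that $k(C)=k(x,y)$ with $p(x)=q(y)$. We have
\[
H^2_{\mathcal D}(C_{/\R},\R(n))=\bigoplus_{\sigma\in\Sigma}H^1(C_\sigma,\C)/H^1(C_\sigma,\R(n)).
\]

Write $\fh(X)$ for the cohomological motive of a smooth variety, in Voevodsky's category with rational coefficients. We use three standard facts over a number field $k'$.
\begin{itemize}
\item The triangulated category of Tate motives has a $t$-structure. Its heart has a weight filtration, satisfies $\Ext^1(\Q,\Q(j))=K_{2j-1}(k')_\Q$ for $j\ge1$, and has no higher $\Ext$ groups \cite{Lev,DG}.
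\item For each complex embedding there is a Hodge realisation, exact for this $t$-structure, which induces Beilinson's regulator on motivic cohomology \cite{Hub,DG}. On $\Ext^1(\Q,\Q(1))$ it is the inclusion $k'^\times_\Q\subset\C^\times_\Q$.
\item For $j\ge2$, the real Hodge realisations are jointly injective on $K_{2j-1}(k')\otimes\R$ \cite{Bor,BG}.
\end{itemize}

\subsection{Relative Kummer motives}

Take finite sets $A,B$ of scalars and finite sets $G_1,\dots,G_r$ of non-zero polynomials. Remove from the $x$-line the set $A$, the poles of $p$, and the zeros of the $g\circ p$ for $g\in\bigcup G_i$. Do the same on the $y$-line, using $B$ and $q$. Let $Y$ be the product of these punctured affine lines, and let $C^\circ\subset C$ be its preimage. The functions
\[
f_g=g(p(x))/g(q(y))
\]
are units on $Y$ and equal $1$ on $C^\circ$.

Let $\cK_i$ be the Kummer extension of $\Q(-1)^{G_i}$ by $\Q$ on $Y$ defined by the $f_g$. It has a de Rham basis $e_0,(e_g)$, with $\nabla e_g=\dlog f_g\cdot e_0$. Geometrically, it is the relative $H^1$ over $Y$ of the complex of varieties
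\[
Y\sqcup\coprod_gY\longrightarrow\coprod_gY\times\bG_m .
\]
The first copy of $Y$ maps by $\sum_g([f_g]-[1])$, and the others by the unit sections. Over $C^\circ$ the first copy splits off, which gives a retraction $\cK_i\to\Q$ killing the $e_g$.

Put $\cT=\bigotimes_i\cK_i$. The fibre product of these complexes, shifted by $r$, defines a motive $\fh(Y,\cT)$ and a map $\fh(Y,\cT)\to\fh(C^\circ)$. The motive $\fh(Y,\cT)$ is mixed Tate over any field containing the punctures.

\begin{definition}
Given a complex embedding, let $E$ be the mixed Hodge structure $H^2$ of the fibre of $\fh(Y,\cT)\to\fh(C^\circ)$. For a parameter $t$, let $E_t$ be the case $A=\{a\}$, $B=\{b\}$, $G_i=\{g_i\}$. Let $E_{t_{\hat s}}$ be obtained from it by making the $s$th set empty.
\end{definition}

Enlarging the sets gives compatible maps between these Hodge structures. There is an exact sequence
\begin{equation}\label{Eseq}
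H^1(Y,\cT)\to H^1(C^\circ)\to E\to H^2(Y,\cT)\to0 .
\end{equation}
The outer terms are Hodge--Tate, and the last has weights between $4$ and $2n$. So $H^1(C)$ injects into $E$, the quotient $T=E/H^1(C)$ is Hodge--Tate, and $W_2E$ is the image of $H^1(C^\circ)$.

Take finite punctures $z,z'$ of the two lines, a set $I\subset\{1,\dots,r\}$, and $g_i\in G_i$ for $i\in I$. Define
\[
\omega(z,g_I,z')=\dlog(x-z)\wedge\dlog(y-z')\otimes\bigotimes_{i\in I}e_{g_i},
\]
with $e_0$ in the other factors. This is a logarithmic form of top degree on $Y\times\bG_m^I$, so it defines a class in $F^{|I|+2}W_{2|I|+4}E$. Its image in the graded piece of that weight is the class of a Milnor symbol, and so is motivic. Put $\omega_t=\omega(a,g_{\{1,\dots,r\}},b)$.

\begin{lemma}\label{spanlemma}
The space $W_{2n-2}E_t$ is the sum of the images of the $W_{2n-2}E_{t_{\hat s}}$.
\end{lemma}

\begin{proof}
As $Y$ is an affine surface, $H^2(Y,\cT)$ is spanned by the classes $\omega(z,g_I,z')$. All except $\omega_t$ come from some $E_{t_{\hat s}}$. By Mayer--Vietoris, $H^1(C^\circ)$ is spanned by classes coming from $E_{t_{\hat\va}}$ and $E_{t_{\hat\vb}}$. The quotient of $E_t$ by all these images is therefore spanned by $\omega_t\in F^n$, so has weight $2n$. The lemma follows by strictness.
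\end{proof}

Over $\C$, the $E_t$ and $E_{t_{\hat s}}$ form admissible variations of mixed Hodge structure on Zariski open sets of parameters \cite{Sai}.

\begin{lemma}\label{GMlemma}
For $I\ne\emptyset$, the Gauss--Manin derivative of $\omega(a,g_I,b)$ is the sum over $i\in I$ of
\begin{multline*}
\dlog f_{g_i}(a,b)\,\omega(a,g_{I\setminus i},b)
-\sum_z\ord_z(g_i\circ p)\dlog(a-z)\,\omega(z,g_{I\setminus i},b)\\
+\sum_{z'}\ord_{z'}(g_i\circ q)\dlog(b-z')\,\omega(a,g_{I\setminus i},z').
\end{multline*}
If only $a$ varies, the derivative of $\omega(a,\emptyset,b)$ comes from a class in $H^1(C^\circ)$ whose residue at each point $\zeta$ with $x(\zeta)=a$ is $\pm\dlog(y(\zeta)-b)$.
\end{lemma}

\begin{proof}
Lift the forms to the total space, using the same formulae. For $I\ne\emptyset$ the lift restricts to zero on $C^\circ$. Its covariant derivative is computed from $\nabla e_g=\dlog f_g\cdot e_0$ and the identity
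\[
\dlog(x-z)\wedge\dlog(x-a)=\dlog(a-z)\wedge\bigl(\dlog(x-a)-\dlog(x-z)\bigr).
\]
For $I=\emptyset$ the lift is closed, and the derivative is given by its restriction to the family of curves $C^\circ$.
\end{proof}

\subsection{Classes from balanced functions}

Choose $\Omega$ to be a small neighbourhood of a general point, so that the variations above are defined on it for each $\sigma$. By Lemma \ref{spanlemma}, there are flat rational sections $\epsilon_j$ of $W_{2n-2}E_t$, each coming from some $E_{t_{\hat s}}$, which form a basis modulo $H^1(C_\sigma)$. For a flat rational section $\tilde\omega$ with the appropriate image in $\gr^W_{2n}$, we can write
\begin{equation}\label{pereq}
\omega_t=(2\pi i)^n\tilde\omega+\sum_j\pi_{\sigma,j}(t)\,\epsilon_j+\Phi_\sigma(t),\qquad\Phi_\sigma(t)\in H^1(C_\sigma,\C).
\end{equation}
The functions $\pi_{\sigma,j}$ and $\Phi_\sigma$ are holomorphic in the $\sigma$-component of $t$. The $\pi_{\sigma,j}$ are periods of the Hodge--Tate variation $T_t=E_t/H^1(C_\sigma)$.

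We now fix the list $(\phi_l)$. It consists of the functions required in \S\ref{balsn} and the real and imaginary parts of all the $\pi_{\sigma,j}$.

\begin{proposition}\label{classprop}
If $\mu$ is balanced, then the class of $\bigl(\sum_t\mu(t)\Phi_\sigma(t)\bigr)_\sigma$ lies in the image of $r_n$.
\end{proposition}

\begin{proof}
Let $A,B,G_i$ consist of all coordinates of points in the support of $\mu$. Let $k'/k$ be a finite extension over which all the punctures of the two lines and of $C^\circ$ are rational.

Over $k'$, the cone of $\fh(C)\to\fh(C^\circ)$ is a sum of copies of $\Q(-1)[-1]$. Let $\mathcal M$ be the fibre of the map from $\fh(Y,\cT)$ to this cone. It is a Tate complex in degrees at most $2$, with a map $\mathcal M\to\fh(C)$. In any Hodge realisation, the map $H^1\mathcal M\to H^1(C)$ vanishes for weight reasons, and we have an exact sequence
\begin{equation}\label{Mseq}
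0\to H^1(C)\to E\to H^2\mathcal M\to H^2(C).
\end{equation}

Put $\omega=\sum_t\mu(t)\omega_t\in F^nE$. It determines a motivic element of $\gr_{2n}^WH^2\mathcal M$ with real coefficients. We lift this element to $\mathrm{Hom}(\Q(-n),H^2\mathcal M)\otimes\R$, one weight at a time.

The first obstruction is a Kummer class with values in $\gr^W_{2n-2}$, and can be computed in one Hodge realisation. For a single $\omega_t$, the logarithmic derivative of this class is given by Lemma \ref{GMlemma}. The class is therefore obtained by omitting $\dlog$ from that formula, up to a flat section of $\C^\times\otimes\gr^W_{2n-2}E_t$.

Now sum against $\mu$. The terms involving $f_{g_i}(a,b)$ cancel by Definition \ref{baldef}(2) for $s=i$. The terms involving a zero $z$ or $z'$ cancel by the same condition for $s=\va$ or $\vb$. The terms involving a pole do not depend on $g_i$, and cancel because $1$ is among the $\phi_l$. So does the flat section, by Lemma \ref{spanlemma}. The first obstruction thus vanishes.

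Take an embedding of $k'$ extending $\sigma$. The image of $\epsilon_j$ in $E$ depends only on $t_{\hat s}$ for some $s$. So \eqref{pereq} and Definition \ref{baldef}(1) give
\begin{equation}\label{realeq}
\omega-\sum_t\mu(t)\Phi_\sigma(t)\in(2\pi i)^nE_\R .
\end{equation}
The image of $\omega$ in $H^2\mathcal M$ is therefore a real Hodge class. Lifts of a class of top weight to a Hodge class are unique, so all later obstructions have zero real Hodge realisation. They lie in sums of groups $K_{2j-1}(k')\otimes\R$ with $j\ge2$, and so vanish.

Since there are no higher $\Ext$ groups, our element lifts further to $\mathrm{Hom}(\Q(-n),\mathcal M[2])\otimes\R$. It then maps to $H^2_{\mathcal M}(C_{k'},\Q(n))\otimes\R$. The regulator of its image is, up to a universal sign, the pullback of the extension \eqref{Mseq}. This is the difference between a lift to $F^nE$ and a real lift, which is $\sum_t\mu(t)\Phi_\sigma(t)$ by \eqref{realeq}. Taking the trace to $k$ and dividing by $[k':k]$ completes the proof.
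\end{proof}

\subsection{Monodromy}

\begin{proposition}\label{monoprop}
Let $\mathsf f_\sigma\colon H^1(C_\sigma,\C)\to\C$ be linear maps, not all zero, and put
\[
F(t)=\operatorname{Re}\sum_\sigma\mathsf f_\sigma(\Phi_\sigma(t)).
\]
Then $F$ is not reducible on $X_M$ for some $M$.
\end{proposition}

\begin{proof}
Suppose otherwise. Write $t=(a,t')$, and let $t'$ run over the grid $X'$ formed by the first $M_0$ terms of the sequences other than that for $a$. Consider the linear equations
\[
\sum_{t_s}w_{t'}(a)\phi_l(a,t')=0\qquad(s\ne\va).
\]
There are $M_0^{r+1}$ unknowns and $O(M_0^r)$ equations. For large $M_0$, Cramer's rule gives a solution, not identically zero, in which each $w_{t'}$ is a polynomial in the functions $\phi_l(a,t'')$, $t''\in X'$.

The values $\beta_{\va,l}(t')$, $t'\in X'$, which occur in reductions of $F$ on $X_M$ form a decreasing sequence of non-empty affine spaces. So one choice works for all $M$. Since the sequence for $a$ is dense, we get
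\[
\sum_{t'}w_{t'}(a)F(a,t')=\sum_{t',l}w_{t'}(a)\phi_l(a,t')\beta_{\va,l}(t')\qquad\text{on }\Omega_\va.
\]

Fix $\sigma$ with $\mathsf f=\mathsf f_\sigma\ne0$. Regard the components of $a$ and their conjugates as independent variables. Freeze all but $a_\sigma$, in such a way that the $w_{t'}$ do not all vanish. We drop $\sigma$ from the notation.

Let $\mathcal X$ be a connected finite \'etale cover of a Zariski open subset of the $a$-line. Choose it so that the $E_{a,t'}$ are unipotent variations, the punctures of $C^\circ$ are sections, and the logarithms of \S\ref{balsn} are periods of Kummer variations. Let $\mathcal R$ be the algebra generated by the periods of unipotent admissible Hodge--Tate variations on $\mathcal X$. Our identity now reads
\begin{equation}\label{releq}
\sum_{t'}w_{t'}\,\mathsf f(\Phi(a,t'))\in\mathcal R,\qquad w_{t'}\in\mathcal R .
\end{equation}
Here $\mathsf f(\Phi(a,t'))$ is the pairing of $\omega_{a,t'}$ with a flat covector extending $\mathsf f$.

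Choose $t'=(b,g_1,\dots,g_r)$ and a base point $*$ with $w_{t'}(*)\ne0$. Let $\mathfrak g$ be the Lie algebra of a unipotent quotient of the complex Malcev completion of $\pi_1(\mathcal X,*)$, by a term of the lower central series, through which all our variations factor. It has a mixed Hodge structure, and acts on their fibres by morphisms of mixed Hodge structures \cite{HZ}. The identity \eqref{releq} survives analytic continuation. By Zariski density, it also survives the action of $\exp\mathfrak g$ on the flat covectors.

Take $\mathsf X\in I^{-1,0}\mathfrak g\oplus I^{0,-1}\mathfrak g$, in Deligne's bigrading. It acts as zero on every Hodge--Tate variation, and so maps each $E_{a,t''}$ into $H^1(C)$. The latter is constant, hence killed by $\mathfrak g$. For $\mathsf N_0,\dots,\mathsf N_r\in\mathfrak g$, the bracket $[\cdots[\mathsf X,\mathsf N_0],\dots,\mathsf N_r]$ therefore kills the Tate periods, and acts on $E_{a,t''}$ as $\mathsf X\mathsf N_0\cdots\mathsf N_r$. Thus
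\begin{equation}\label{killeq}
\sum_{t''}w_{t''}(*)\,\mathsf f\bigl(\mathsf X\mathsf N_0\cdots\mathsf N_r\,\omega_{*,t''}\bigr)=0 .
\end{equation}

For $i\ge1$, let $\mathsf N_i$ be the logarithm of a loop around a puncture of $\mathcal X$ above a zero of $g_i\circ p$. Let $\mathsf N_0$ be the logarithm of a loop around a puncture above $x(\zeta_0)$, where $\zeta_0\in C$ satisfies $y(\zeta_0)=b$. The grid is in general position. So if $t''\ne t'$, the variation $E_{a,t''}$ extends across one of these punctures, and its term in \eqref{killeq} vanishes.

It remains to compute the term of $t'$. Each $\mathsf N_i$ lowers weights by $2$, and acts on the graded pieces through the residue of the connection. Classes coming from $E_{t_{\hat\va}}$ are constant in $a$, so are killed by $\mathfrak g$. Modulo such classes and lower weights, Lemma \ref{GMlemma} shows that $\mathsf N_1\cdots\mathsf N_r\,\omega_t$ is a non-zero multiple of $\omega(a,\emptyset,b)$.

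Since $x$ and $y$ generate the function field and $b$ is general, exactly one section $\zeta\colon\mathcal X\to C$ with $x(\zeta)=a$ has $y(\zeta)=b$ at the puncture chosen for $\mathsf N_0$. By the last part of Lemma \ref{GMlemma}, $\mathsf N_0\cdots\mathsf N_r\,\omega_t$ comes from a class in $H^1(C^\circ)$ with non-zero residue at $\zeta$, and with all its other residues at constant points.

A loop in $\mathcal X$ changes such a class by a fixed non-zero multiple of the Poincar\'e dual of the path traced by $\zeta$. So \eqref{killeq} says that $\mathsf f$ vanishes on the Poincar\'e dual of $\zeta_*\mathsf X$. The classes $\mathsf X$ span $H_1(\bar{\mathcal X},\C)$, where $\bar{\mathcal X}$ is the smooth compactification, and $\zeta\colon\bar{\mathcal X}\to C$ is surjective. Hence $\mathsf f=0$, a contradiction.
\end{proof}

\subsection{Surjectivity}\label{finalsn}

Now let $k$ be any number field.

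\begin{theorem}\label{mainthm}
Let $C/k$ be a smooth projective geometrically connected curve. Suppose that $C_{\bar k}$ is dominated by an irreducible component of a curve $p(x)=q(y)$, with $p,q$ non-constant rational functions. Then for every $n\ge3$ the regulator
\[
r_n\colon H^2_{\mathcal M}(C,\Q(n))\otimes\R\longrightarrow H^2_{\mathcal D}(C_{/\R},\R(n))
\]
is surjective.
\end{theorem}

\begin{proof}
The regulator commutes with transfers along finite maps, and these are surjective on Deligne cohomology. We may therefore replace $C$ by the smooth model of the component, and enlarge $k$. After M\"obius changes of $x$ and $y$, we are in the situation considered above.

Suppose that a non-zero real functional vanishes on the image of $r_n$. Write it as $\operatorname{Re}\sum_\sigma\mathsf f_\sigma$, and form $F$ as in Proposition \ref{monoprop}. By Proposition \ref{classprop}, we have $\sum_t\mu(t)F(t)=0$ for every balanced $\mu$. By Theorem \ref{regthm}, $F$ is reducible on every $X_M$. This contradicts Proposition \ref{monoprop}.
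\end{proof}

\begin{corollary}\label{maincor}
For every $n\ge3$, the regulator $r_n$ is surjective, and $K_{2n-2}(C)$ has rank at least $\mathsf g[k:\Q]$, in each of the following cases:
\begin{enumerate}
\item $C_{\bar k}$ has a map to $\bP^1$ whose monodromy group embeds in $\mathrm{PGL}_2(\bar k)$;
\item $C_{\bar k}$ has gonality at most four, for instance if $C$ is elliptic, hyperelliptic, or of genus at most six;
\item $C_{\bar k}$ is an abelian cover of $\bP^1$, for instance a Fermat curve.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), let $\tilde F/\bar k(x)$ be the Galois closure, with group $\Gamma\subset\mathrm{PGL}_2(\bar k)$, which we may assume non-trivial. Twisting $\bP^1$ by $\Gamma$ gives a conic over $\bar k(x)$, and by Tsen's theorem this has infinitely many rational points. These are the elements $y\in\bP^1(\tilde F)$ on which the Galois action agrees with the M\"obius action.

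Choose such a $y$ with trivial stabiliser. Then $y$ is non-constant and $\tilde F=\bar k(x,y)$. If $q\colon\bP^1\to\bP^1/\Gamma$ is the quotient map, then $q(y)$ is Galois invariant, so equals $p(x)$ for some $p$. Theorem \ref{mainthm} applies.

Case (2) follows because $S_4$ embeds in $\mathrm{PGL}_2(\bar k)$, and because the gonality is at most $(\mathsf g+3)/2$. In case (3), the cohomology $H^1(C)$ is spanned by pullbacks from cyclic covers of the line, to which (1) applies.
\end{proof}

\begin{remark}
No integrality condition is needed in these weights. Let $\mathcal C$ be a regular proper model of $C$ over $\cO$. The groups $K'_{2n-3}$ of its closed fibres are torsion for $n\ge3$, by the theorems of Quillen and Harder on finite fields and on curves over them. By localisation, every class constructed here therefore comes from $K_{2n-2}(\mathcal C)\otimes\R$.
\end{remark}

\begin{remark}
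The equation $p(x)=q(y)$ serves only to supply a rational surface, with rational boundary curves, carrying many units which equal $1$ on $C$. We do not know how to find such a surface for an arbitrary curve. The proof of Theorem \ref{regthm} also uses compactness, so it gives no bound for the heights of the parameters needed.
\end{remark}

\end{document}
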